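\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}\def\bS{\mathbb{S}}\def\bZ{\mathbb{Z}}
\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}\def\cZ{\mathcal{Z}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eee}{\mathrm{e}}
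\newcommand{\gin}{g_{\mathrm{in}}}

\begin{document}

\title[Sign patterns of bubbles]{Sign patterns in the soliton resolution\\ for equivariant wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite energy $k$-equivariant wave map $\bR^{1+2}\to\bS^2$ resolves into radiation and finitely many bubbles, each carrying a sign. We determine which sequences of signs occur, for every $k$, in finite and in infinite time. If $k\in\{1,2\}$, exactly the alternating sequences occur. If $k\ge3$, all sequences occur. In particular, there are bubble towers of any height for $k=1$, and towers of equal signs for $k\ge3$. For $k\in\{1,2\}$, every solution whose polar angle changes by at least $2\pi$ between the origin and infinity blows up in finite time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Fix an integer $k\ge1$. A $k$-equivariant wave map $\bR^{1+2}\to\bS^2$ is described by its polar angle $\psi(t,r)$, which solves
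\begin{equation}\label{eq:wm}
\partial_t^2\psi-\partial_r^2\psi-\frac1r\partial_r\psi+k^2\frac{\sin2\psi}{2r^2}=0.
\end{equation}
We write $\bs\psi=(\psi,\partial_t\psi)$. The flow preserves the energy
\[
E(\bs\psi)=\pi\int_0^\infty\Big(\psi_t^2+\psi_r^2+k^2\frac{\sin^2\psi}{r^2}\Big)r\ud r,
\]
as well as each class $\cE_{\ell,m}$ of finite energy states with $\psi(0)=\ell\pi$ and $\psi(\infty)=m\pi$. The space $\cE=\cE_{0,0}$ is normed by
\[
\|(\psi_0,\dot\psi_0)\|_\cE^2=\int_0^\infty\Big(\dot\psi_0^2+(\partial_r\psi_0)^2+k^2\frac{\psi_0^2}{r^2}\Big)r\ud r,
\]
and $\cE(r\le R)$ denotes the localized norm. The Cauchy problem is locally well posed in $\cE_{\ell,m}$, and singularities form only at $r=0$; see \cite{STZ}. The \emph{bubbles} are the static solutions $\pm Q_\lambda$, where $Q_\lambda(r)=Q(r/\lambda)$ and $Q(r)=2\arctan r^k$. We set $\bs Q_\lambda=(Q_\lambda,0)$ and $\bs\pi=(\pi,0)$.

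\subsection{Soliton resolution and multi-bubble solutions}
Building on the sequential decompositions of C\^ote \cite{Cote} and Jia and Kenig \cite{JiaK}, Jendrej and Lawrie \cite{JL-two} proved that for $k\in\{1,2\}$ a solution in $\cE$ of energy below $4E(\bs Q)$ has one of four behaviors. It scatters, or blows up with one bubble, or blows up with two bubbles of opposite signs, or is global with two such bubbles. The restrictions were later removed by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} for $k=1$, and by Jendrej and Lawrie for all $k$.

\begin{theorem}[{\cite[Theorem 1]{JL-res}}]\label{thm:res}
Let $\bs\psi:[0,T_+)\to\cE_{\ell,m}$ be a maximal solution of \eqref{eq:wm}. There are $N\ge0$, signs $\iota_j\in\{-1,1\}$ and continuous scales $\lambda_j(t)$ such that, as $t\to T_+$,
\[
\Big\|\bs\psi(t)-\ell\bs\pi-\sum_{j=1}^N\iota_j\bs Q_{\lambda_j(t)}-\bs\psi^*(t)\Big\|_\cE+\sum_{j=1}^N\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\to0 .
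\]
If $T_+=\infty$, then $\lambda_{N+1}=t$ and $\bs\psi^*(t)\in\cE$ solves the linearization of \eqref{eq:wm} at $0$. If $T_+<\infty$, then $N\ge1$, $\lambda_{N+1}=T_+-t$, and $\bs\psi^*$ is a fixed finite energy state vanishing at $r=0$. In both cases $\|\bs\psi^*(t)\|_{\cE(r\le\lambda_{N+1}/2)}\to0$.
\end{theorem}

We call $(\iota_1,\dots,\iota_N)$ the \emph{pattern} of the solution. It is \emph{alternating} if $\iota_{j+1}=-\iota_j$ for all $j<N$.

Theorem \ref{thm:res} does not say which patterns occur. Blow-up with one bubble was found in \cite{KST,RS,RR}. Jendrej \cite{J} constructed global two-bubble solutions, and Hwang and Kim \cite{HK} obtained global alternating towers of any height for $k\ge3$. For $k=2$, finite time alternating towers were built by Jendrej and Krieger \cite{JK} for $N=2$, and by Krieger and Palacios \cite{KP} for all $N$. In the other direction, Rodriguez \cite{R} excluded two-bubbles without radiation for $k=1$. Jendrej, Yin and Zhao \cite{JYZ} excluded blow-up with smooth radiation for $k\ge2$.

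Two questions raised in \cite{JL-two} have, to our knowledge, remained open. Can there be several bubbles of the same sign? Can there be more than one bubble when $k=1$? The second is asked again in \cite{JL-res}.

\subsection{Statement of the results}
We give the complete list of patterns.

\begin{mainthm}\label{thm:main}
Let $k\ge1$, $N\ge1$ and $\vec\iota\in\{-1,1\}^N$. The following are equivalent.
\begin{enumerate}[(i)]
\item Some finite energy solution with $T_+<\infty$ has pattern $\vec\iota$.
\item Some finite energy solution with $T_+=\infty$ has pattern $\vec\iota$.
\item Either $k\ge3$, or $\vec\iota$ is alternating.
\end{enumerate}
\end{mainthm}

\begin{corollary}\label{cor}
If $k\in\{1,2\}$ and $|m-\ell|\ge2$, then every solution in $\cE_{\ell,m}$ blows up in finite time, in both time directions. In all other cases $\cE_{\ell,m}$ contains a solution with $T_+=\infty$.
\end{corollary}

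Theorem \ref{thm:main} combines a rigidity statement with a construction.

\begin{mainthm}\label{thm:rigid}
If $k\in\{1,2\}$, the pattern of every finite energy solution is alternating.
\end{mainthm}

\begin{mainthm}\label{thm:exist}
Let $\delta>0$, and let $\vec\iota\in\{-1,1\}^N$, $N\ge1$, be alternating if $k\le2$ and arbitrary if $k\ge3$. There exist a blow-up solution and a forward global solution with pattern $\vec\iota$. Both belong to $\cE_{0,\sum\iota_j}$ and have energy at most $NE(\bs Q)+\delta$.
\end{mainthm}

\subsection{Comments on the results}
Theorem \ref{thm:rigid} assumes nothing about the radiation, the energy or the class. Theorem \ref{thm:exist} shows that it fails for every $k\ge3$. It also shows that both two-bubble alternatives in the main theorem of \cite{JL-two} occur, for $k=1$ and for $k=2$.

The cases of Theorem \ref{thm:exist} covered by the works above are reproved here, but those works give finer information, such as the absence of radiation in \cite{J,HK}. Our towers are sustained by rapidly oscillating radiation. We do not classify the possible rates or radiation terms, and we do not claim that the new patterns occur with smooth radiation.

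\subsection{Comments on the proofs}
The following heuristics are not used in the proofs. A bubble of sign $+1$ and scale $\lambda$, placed in a field $V(t)r^k$, feels a force proportional to $-V\lambda^{k-1}$. An outer bubble of the same sign therefore pushes it inward. Fast radiation adds an averaged quadratic force, as for Kapitza's pendulum \cite[\S30]{LL}, and this force also points inward. It can balance the attraction of an opposite bubble, which gives towers for $k=1,2$. There is also an averaged cubic force, of either sign. It is dominated by the quadratic one if $k\le2$, but can exceed it if $k\ge3$.

For Theorem \ref{thm:rigid} we correct the momentum of a bubble until it satisfies a differential inequality of Riccati type. Virial and Morawetz corrections of modulation equations appear in \cite{RS,RR,J,JL-thr,JL-res,HK}. Here the ratios of the scales may be far smaller than the radiation, so the quadratic terms must be given an exact sign; see \eqref{eq:core}.

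For Theorem \ref{thm:exist} we insert an innermost bubble into a given solution. This induction, and the alternation of inner elliptic and outer wave equations in Section \ref{ssec:k2}, follow the ideas of \cite{KST,JK,KP}. To pass from approximate to exact solutions we use the classical device of exchanging the roles of $t$ and $r$. No spectral theory is needed.

\section{Preliminaries}

\subsection{Notation}
Set $x=\log r$ and $\nabla=(\partial_t,\partial_r)$. Integrals without a differential are taken with respect to $\mathrm{d}x$, over $\bR$ unless indicated, and $\|\cdot\|$ is the norm of $L^2(\mathrm{d}x)$. We fix a smooth cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $f(\psi)=\frac{k^2}{2}\sin2\psi$, equation \eqref{eq:wm} reads
\[
\cR(\psi):=\psi_{xx}-r^2\psi_{tt}-f(\psi)=0 .
\]
Given $\lambda>0$, put $y=r/\lambda$, $\sigma=\sin Q_\lambda=2y^k/(1+y^{2k})$ and $c=\cos Q_\lambda$. Then
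\[
\sigma_x=kc\sigma,\qquad c_x=-k\sigma^2,\qquad y^k\sigma=1-c,\qquad L\sigma=0,
\]
where $L=\partial_x^2-f'(Q_\lambda)=\partial_x^2-k^2+2k^2\sigma^2$. Moreover,
\begin{equation}\label{eq:taylor}
\begin{gathered}
(Q_\lambda+g)_{xx}-f(Q_\lambda+g)=Lg+2k^2\sigma cg^2+\cN(g),\\
\cN(g)=k^2(1-2\sigma^2)\big(g-\tfrac12\sin2g\big)+2k^2\sigma c\,(\sin^2g-g^2).
\end{gathered}
\end{equation}

\subsection{The Cauchy problem with data on the axis}

\begin{lemma}\label{lem:side}
Let $\Delta=\{r_0<r\le r_1,\ |t-t_1|\le R-r\}$.
\begin{enumerate}[(a)]
\item Let $r_0=0$, $\alpha\ge k+\frac14$, and $|\cR(\psi_a)|\le\delta r^\alpha$ in $\Delta$. There is a unique $C^1$ solution $\psi$ with $|\psi-\psi_a|+r|\nabla(\psi-\psi_a)|=O(r^{k+1/4})$. It satisfies
\[
|\psi-\psi_a|+r|\nabla(\psi-\psi_a)|\lesssim\delta r^\alpha .
\]
\item Let $r_0>0$, and let $U$ be $r^{1/2}$ times the difference of two $C^1$ solutions. Let $U_0$ solve $\partial_r^2U_0=\partial_t^2U_0$ with the Cauchy data of $U$ on $r=r_0$. If $|U_0|\le\delta r^{k+3/4}$ in $\Delta$, then
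\[
|U|+r|\nabla(U-U_0)|\lesssim\delta r^{k+3/4}.
\]
\end{enumerate}
The constants depend only on $k$.
\end{lemma}

\begin{proof}
For $U=r^{1/2}(\psi-\psi_a)$, the equation becomes
\[
U_{rr}-U_{tt}=r^{-3/2}\Big(f(\psi_a+r^{-1/2}U)-f(\psi_a)-\tfrac14r^{-1/2}U-\cR(\psi_a)\Big).
\]
The right side is Lipschitz in $U$ with constant $(k^2+\frac14)r^{-2}$. The Duhamel operator
\[
G\mapsto\frac12\int_{r_0}^r\int_{|t'-t|\le r-r'}G\ud t'\ud r'
\]
is positive, and sends $r^{\alpha-3/2}$ to a function bounded by $(\alpha^2-\frac14)^{-1}r^{\alpha+1/2}$. Since $\alpha^2>k^2+\frac12$, the integral equation is a contraction for the norm $\sup r^{-\alpha-1/2}|U|$. Differentiating it gives the gradient bounds. In (b), take $\alpha=k+\frac14$.
\end{proof}

We treat both parts of Theorem \ref{thm:exist} together. Let $J=[t_0,\infty)$ in the global case. Let $J=(0,t_0]$ in the blow-up case, where the singularity forms backward in time at $t=0$. Put $\tau=\max(t,1/t)$. Limits are taken as $\tau\to\infty$, and we freely shrink $J$ by changing $t_0$. A smooth function on $J$ is \emph{tempered} if it and each of its derivatives are bounded by some power of $\tau$.

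For smooth $V$ we have $\cR(V(t)r^k)=O(|V''|r^{k+2}+|V|^3r^{3k})$. Lemma \ref{lem:side}(a) thus defines a solution $\psi_V$ on $\{t\pm r\in J\}$, with $\psi_V\sim Vr^k$ at the axis. Note that $\psi_{-V}=-\psi_V$.

\begin{definition}\label{def:type}
A tempered function $V$ has \emph{type} $(\iota_1,\dots,\iota_N)$ if there are continuous scales $\tau^{-C}\le\lambda_1\ll\dots\ll\lambda_N\ll t$ such that, with $m=\sum\iota_j$,
\begin{gather}
\Big\|\bs\psi_V(t)-\sum\iota_j\bs Q_{\lambda_j(t)}\Big\|_{\cE(r\le t/2)}\to0,\label{eq:type1}\\
\int_J\big(t|\nabla\psi_V|^2+t^{-1}|\psi_V-m\pi|^2\big)(t,t/2)\ud t<\infty.\label{eq:type2}
\end{gather}
The last integral is over those $t$ for which the integrand is defined.
\end{definition}

\subsection{Extension to a finite energy solution}

\begin{lemma}\label{lem:ext}
Let $V$ have type $\vec\iota$ with $N\ge1$, and let $\delta>0$. There is a solution in $\cE_{0,m}$, of energy at most $NE(\bs Q)+\delta$, which equals $\psi_V$ for $r\le t/2$ and large $\tau$. It is forward global, respectively blows up at $t=0$, with pattern $\vec\iota$.
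\end{lemma}

\begin{proof}
After shrinking $J$, the integral \eqref{eq:type2} is as small as we wish. Put $U=r^{1/2}(\psi_V-m\pi)$, $u=t-r$ and $v=t+r$. In the wedge $\{u,v\in J,\ u\le v/3\}$ we have $|U_{uv}|\lesssim|U|/v^2$.

On the ray $u=\kappa v$, let $n_1(\kappa)$ and $n_2(\kappa)$ be the $L^2(\mathrm{d}v)$ norms of $U/v$ and $U_v$, and let $n_3(\kappa)$ be the $L^2(\mathrm{d}u)$ norm of $U_u$. Integrate along $v=\mathrm{const}$ for the first two, and along $u=\mathrm{const}$ for the third. Minkowski's inequality gives
\[
\sum_in_i(\kappa)\le\sum_in_i(\tfrac13)+C\int_\kappa^{1/3}\frac{n_1(s)+n_3(s)}{\sqrt s}\ud s .
\]
By Gronwall's lemma, the $n_i$ are uniformly small. The same integrations then bound $\sup_u|U|/v$ and $\sup_u|U_v|$ in $L^2(\mathrm{d}v)$, and $\sup_v|U_u|$ in $L^2(\mathrm{d}u)$. Hence $\bs\psi_V-m\bs\pi$ has small energy norm on every time slice of the wedge, and small flux through every outgoing ray in it.

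In the blow-up case, extend $\bs\psi_V(t_0/2)$ to $r\ge t_0/2$ with small energy and solve backward. By finite speed of propagation the solution equals $\psi_V$ for $r<t$. It exists for $0<t\le t_0/2$, and blows up at $t=0$ by \eqref{eq:type1}.

In the global case, solve the characteristic problem backward in the triangle
\[
t\ge2t_0,\qquad t-t_0\le r\le2n-t_0-t.
\]
The data are $\psi_V$ on the left side and the constant $\psi_V(n,n-t_0)$ on the right side. The nonlinearity is globally Lipschitz there, so a solution exists. Both fluxes are small uniformly in $n$, hence so is the energy on each time slice. Glue this solution to $\psi_V$ and let $n\to\infty$ along a subsequence, using the Arzel\`a--Ascoli theorem. The limit is a finite energy solution for $t\ge2t_0$, equal to $\psi_V$ for $r\le t-t_0$.

In both cases \eqref{eq:type1} gives the energy bound and identifies the pattern.
\end{proof}

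\section{Alternation of the signs}

This section proves Theorem \ref{thm:rigid}. Let $k\in\{1,2\}$, and suppose that $j$ is the smallest index with $\iota_j=\iota_{j+1}$. By the symmetries $\psi\mapsto\pm\psi+n\pi$, we may assume that the $j$-th bubble rises from $0$ to $\pi$. Then $\iota_{j+1}=1$, and $\iota_{j-1}=-1$ if $j\ge2$.

\subsection{Localization}
Fix a small $\eta>0$ and a large $T$. Take $t_n\to T_+$, translate $t_n$ to $0$, and rescale so that $\lambda_{j+1}(0)^{-k}=\eta$. We work on $|t|\le T$ with $n$ large. Implicit constants do not depend on $\eta$, $T$ or $n$.

By Theorem \ref{thm:res}, $\psi_t\to0$ in $L^2(r\ud r)$ on bounded sets, uniformly in $t$. Thus $\psi(t)-\psi(0)\to0$ there. Since $\lambda_{j+1}$ is continuous, it follows that $\lambda_{j+1}(t)^{-k}\to\eta$ uniformly.

Let $\cZ\ge0$ be a nonzero smooth function of $y$, compactly supported in $(0,\infty)$. The implicit function theorem gives a $C^1$ scale $\lambda=(1+o(1))\lambda_j$ with $\int(\psi-Q_\lambda)\cZ=0$. Set
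\[
g=\chi(r)(\psi-Q_\lambda),\qquad v=\chi(r)\psi_t,\qquad b=\lambda'/\lambda,\qquad\phi=\lambda^{-k}\sigma .
\]
Then $\phi_t=-kb(1+c)\phi$, and by \eqref{eq:taylor},
\[
g_t=v+kb\chi\sigma,\qquad r^2v_t=Lg+2k^2\sigma cg^2+\cN(g)+\cC .
\]
The error $\cC$ is supported in $1\le r\le2$. There $\psi-Q_\lambda=2\eta r^k+O(\eta^2)$ in $H^1$, and $\phi=2r^{-k}+o(1)$. Hence
\begin{equation}\label{eq:force}
\|\cC\|\lesssim\eta,\qquad\int\phi\,\cC=-4\eta\int(\chi_{xx}+2k\chi_x)+O(\eta^2)=8k\eta+O(\eta^2).
\end{equation}

Write $g=\gin+g_s$, where $\gin=\sum_{i<j}\iota_i(Q_{\lambda_i}-\pi)$. Then $\|g_s\|_{H^1(\mathrm{d}x)}+\|rv\|\lesssim\eta$. We define
\begin{gather*}
F=\int_{-\infty}^xr^2\phi v,\qquad Z=\int_{-\infty}^xr^2\phi g,\qquad P=F|_{x=\infty},\\
B=\lambda^k\int\frac{F^2}{r^2},\qquad M=\int\phi g^2,\qquad M_*=\int\phi\sigma g^2,\qquad I=\frac{\lambda_{j-1}^k}{\lambda^{2k}},
\end{gather*}
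with $I=0$ if $j=1$.

Differentiating the orthogonality condition gives $|b|\lesssim|\int v\cZ|$. Substitute $v=F_x/(r^2\phi)$ and integrate by parts. This yields the first of the following bounds, and Cauchy--Schwarz gives the second, for any function $w$:
\begin{equation}\label{eq:b}
\lambda^{-k}(\lambda')^2\lesssim B,\qquad|b|\int|Fw|\lesssim B\|yw\| .
\end{equation}

Next, $|\gin|\lesssim\min(1,(\lambda_{j-1}/r)^k)$, so $\int\phi\gin^2\lesssim I$. Also $|g|^3\lesssim|\gin|^3+|g|g_s^2$. Therefore
\begin{equation}\label{eq:cubic}
\int\phi|g|^3\lesssim I+\eta M,\qquad\int\phi^{1/2}(\sigma g^2+|g|^3)\lesssim I^{1/2}+\eta M^{1/2}.
\end{equation}
If $j\ge2$, then $\gin(\lambda_{j-1}\,\cdot)\to\pi-Q>0$. By dominated convergence, $I^{-1}\int\phi\cN(\gin)$ has a positive limit. Since $|\cN(g)-\cN(\gin)|\lesssim\eta(g^2+\gin^2)$, there is $c_0>0$ with
\begin{equation}\label{eq:inner}
\int\phi\cN(g)\ge c_0I-C\eta M .
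\end{equation}

For a multiplier $w$ depending linearly on $g$, put $\cJ_w=\int F_xw$. Using $\phi Lg=\partial_x(\phi(g_x-kcg))$, we find
\begin{equation}\label{eq:J}
\begin{aligned}
\cJ_w'={}&-\int\phi(g_x-kcg)w_x+\int F_xw_t+kb\int F\,\partial_x\big((1+c)w\big)\\
&+\int\phi w\big(2k^2\sigma cg^2+\cN(g)+\cC\big).
\end{aligned}
\end{equation}
As usual, such identities extend to finite energy solutions by regularization. Every multiplier below satisfies $|w|+|w_x|\lesssim\log(2+y+y^{-1})$, so the third term is $O(B)$ by \eqref{eq:b}. By \eqref{eq:cubic}, the fourth term is
\begin{equation}\label{eq:fourth}
O\big(\eta(M+I+\eta)\big)\ \text{ if }|w|\lesssim\eta,\qquad O\big(M^{1/2}(I^{1/2}+\eta)+\eta M\big)\ \text{ if }\phi w^2\lesssim M .
\end{equation}

\subsection{The main identity}
We have
\[
P'=\int\phi\big(2k^2\sigma cg^2+\cN(g)+\cC\big)-k^2b\int\sigma^2F .
\]
Take $w_0=k\int_x^\infty\sigma g$. Then $|w_0|+|\partial_xw_0|\lesssim\eta$, so the third term of \eqref{eq:J} is $O(\eta B)$. The first term is
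\[
k\int\phi\sigma g(g_x-kcg)=-2k^2\int\phi\sigma cg^2 .
\]
The second term is
\[
k\int F\,\partial_t(\sigma g)=k\lambda^k\int\frac{FF_x}{r^2}+k^2b\int F(\chi\sigma^2-c\sigma g)=kB+k^2b\int\sigma^2F+O(\eta B).
\]
The indefinite quadratic terms cancel against those of $P'$. With \eqref{eq:force} and \eqref{eq:inner}, and after decreasing $c_0$, we obtain
\begin{equation}\label{eq:core}
(P+\cJ_{w_0})'\ge kB+c_0(I+\eta)-C\eta(B+M).
\end{equation}

It remains to absorb $\eta M$. We first control $g$ near $y=1$. Let $\zeta\ge0$ be a smooth compactly supported function of $y$. Define $w_1$ by $w_1|_{x=\infty}=0$ and
\[
\partial_xw_1=\sigma^{-2}\int_{-\infty}^x\sigma(\zeta g-\mu\cZ),\qquad\mu=\frac{\int\sigma\zeta g}{\int\sigma\cZ}.
\]
Thus $\partial_xw_1$ is supported in a fixed compact range of $y$, and $|w_1|\lesssim_\zeta\eta$.

Since $g_x-kcg=\sigma(g/\sigma)_x$ and $\int g\cZ=0$, the first term of \eqref{eq:J} equals $\lambda^{-k}\int\zeta g^2$. The second equals $-\int F\,\partial_t\partial_xw_1$. In it, $v=F_x/(r^2\phi)$ occurs only under an integral sign, so one integration by parts and \eqref{eq:b} bound it by $C_\zeta B$. Hence
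\begin{equation}\label{eq:loc}
\cJ_{w_1}'\ge\lambda^{-k}\int\zeta g^2-C_\zeta\big(B+\eta(M+I+\eta)\big).
\end{equation}

\subsection{Estimates away from the bubble}

\begin{lemma}\label{lem:K}
There are a functional $\cK$ and $c_1>0$ such that
\[
\cK'\ge c_1M-C(B+I+M_*+\eta^2)+\begin{cases}c_1P^2,&k=1,\\-CP^2,&k=2.\end{cases}
\]
Moreover, $|\cK|\lesssim1$ if $k=1$, and $|\cK|\lesssim\eta M^{1/2}$ if $k=2$.
\end{lemma}

\begin{proof}
\textbf{The case $k=1$.} Put $H=\int F^2/r$. Since $F=P$ for $r\ge2$, we have $H\ge P^2/2$.

Take $w=Z/r$, so that $w_x=(1-c)g-w$. Then $|w|+|w_x|\lesssim\eta$, and Hardy's inequality gives $\int\phi w^2\lesssim M$. After an integration by parts, the first term of \eqref{eq:J} is $O(M)$. Further, $Z_t=F+\lambda'Z_1$, where
\[
Z_1=\int_{-\infty}^xy\big((1-c)\chi\sigma-\sigma^2g\big),\qquad|Z_1|+|\partial_xZ_1|\lesssim\log(1+y^2).
\]
The second term of \eqref{eq:J} is therefore $\frac12H+O((BH)^{1/2})$. This gives
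\begin{equation}\label{eq:W}
\cJ_w'\ge\tfrac14H-C(B+M+I+\eta^2).
\end{equation}

Next let $\alpha=(\lambda+r)^{-1}$, $\beta=-\frac12\alpha_x$, and $\cV=-\int r^2v(\alpha g_x+\beta g)$. Write the equation as
\[
r^2v_t=g_{xx}-f(g)+S+\cC,\qquad S=2\sigma c\sin^2g+\sigma^2\sin2g .
\]
Integration by parts gives
\begin{align*}
\cV'={}&\lambda\|r\alpha v\|^2+\int\Big(\beta\big(\sin^2g+gf(g)\big)-\tfrac12\beta_{xx}g^2\Big)-\int(S+\cC)(\alpha g_x+\beta g)\\
&-\lambda'\int F_x\big(\alpha(\chi_x+c\chi)+\beta\chi\big)-\int r^2v(\alpha_tg_x+\beta_tg).
\end{align*}
We estimate the four integrals in order.
\begin{itemize}
\item We have $\beta\simeq\phi$ and $\beta_{xx}\le\beta$. So the first is at least $\frac32\int\beta g^2-C\int\phi|g|^3$.
\item After integrating $S\alpha g_x$ by parts, the second is $O(\int\phi|g|^3+M_*+\eta^2)$.
\item The third term is bounded by $C|\lambda'|\int\alpha|F|\lesssim(BH)^{1/2}$.
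\item We have $|\alpha_t|+|\beta_t|\lesssim|\lambda'|\alpha^2$ and $\|r\alpha g_x\|+\|r\alpha g\|\lesssim1$. So the fourth is bounded by $\lambda\|r\alpha v\|^2+CB$.
\end{itemize}
By \eqref{eq:cubic} and \eqref{eq:W}, we may take $\cK=\cV+\delta_0\cJ_w$ with a small fixed $\delta_0$. The bound $|\cK|\lesssim1$ follows from Cauchy--Schwarz.

\medskip
\textbf{The case $k=2$.} Now $r^2\phi=1-c$ and $b^2\lesssim B$. Put $W=Z/(1-c)$, so that $W_x=g-2(1+c)W$. With $\chi_\lambda=\chi(y)$, take
\[
w=-Z+\int_x^\infty\chi_\lambda(2W-g).
\]
Hardy's inequality and Cauchy--Schwarz give
\[
\int_{y\le2}\phi W^2+\int\phi w^2+\sup\phi w^2\lesssim M .
\]
In particular $\cK:=\cJ_w$ satisfies $|\cK|\lesssim\|rv\|\,\|\phi^{1/2}w\|\lesssim\eta M^{1/2}$.

After integration by parts, the first term of \eqref{eq:J} equals
\[
-\int\phi\big(3c(1-c)+\sigma^2\big)g^2+\int\phi\chi_\lambda\big((3c-2)g^2+4(1-c)gW\big)+\int\phi\,\partial_x\chi_\lambda\big(\tfrac12g^2-2gW\big).
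\]
This is $6\int_{y\ge1}\phi g^2+\int_{y\le1}\phi g^2+O((MM_*)^{1/2})$.

For the second term we use
\begin{equation}\label{eq:Zt}
Z_t=F+2bZ_1,\qquad Z_1=\int_{-\infty}^x\big((1-c)\chi\sigma-\sigma^2g\big).
\end{equation}
Here $|Z_1|\lesssim1-c$ and $|\partial_xZ_1|\lesssim\sigma$. The part of $\int F_xw_t$ without a factor $b$ is
\[
-\frac{P^2}2+\int\chi_\lambda\frac{F(2F-F_x)}{1-c}=-\frac{P^2}2+\int\Big(\chi_\lambda+\frac{\partial_x\chi_\lambda}{2(1-c)}\Big)F^2=O(P^2+B).
\]
The rest is $O(|bP|+|b|\int\sigma|F|+|b|\int_{y\le2}|F|)=O(P^2+B)$. We conclude by \eqref{eq:fourth} and Young's inequality.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Since $\sigma\to0$ at both ends, we can fix $\zeta$ so that the term $CM_*$ in Lemma \ref{lem:K} is at most $\frac12c_1M+\lambda^{-k}\int\zeta g^2$. Set
\[
\widehat P=P+\cJ_{w_0}+\delta(\cK+\cJ_{w_1}).
\]
Take $\delta$ small, and then $\eta$ small depending on $\delta$. By \eqref{eq:core}, \eqref{eq:loc} and Lemma \ref{lem:K},
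\[
\widehat P'\ge\tfrac12B+\tfrac14c_1\delta M+\tfrac12c_0\eta+\begin{cases}c_1\delta P^2,&k=1,\\-C\delta P^2,&k=2.\end{cases}
\]

If $k=1$, then $|\widehat P-P|\lesssim1$. Hence $\widehat P'\ge c_\eta(1+\widehat P^2)$, with $c_\eta>0$ independent of $T$. This is impossible on $[-T,T]$ for large $T$.

If $k=2$, then $|\widehat P-P|\lesssim\eta M^{1/2}$. Let $\Gamma=Z|_{x=\infty}$. By \eqref{eq:Zt}, $\Gamma'=P+O(B^{1/2})$, so
\[
\Gamma'\widehat P\ge\tfrac12P^2-CB-C\eta^2M .
\]
Choose $\theta\in(0,1)$ with $C\theta\le\frac12$, and take $\delta\ll\theta$ above. Then $Y=\eee^{\theta\Gamma}\widehat P$ satisfies
\[
Y'\ge c_\eta\eee^{\theta\Gamma}X,\qquad X:=1+M+P^2 .
\]
Split the integral defining $\Gamma$ at $r=(1+M)^{-1/2}$. Use Cauchy--Schwarz below this radius, and $(1-c)|g|\lesssim\eta$ above it. This gives $|\Gamma|\lesssim1+\eta\log(1+M)$, and hence $\eee^{\theta|\Gamma|}\lesssim X^{1/8}$. Therefore $|Y|\lesssim X^{5/8}$ and
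\[
Y'\gtrsim c_\eta X^{7/8}\gtrsim c_\eta(1+|Y|)^{7/5}.
\]
This is again impossible for large $T$.
\end{proof}

\section{Approximate solutions}

We return to the interval $J$. The auxiliary notation of the previous section is no longer in force.

\subsection{Oscillating functions}\label{ssec:osc}
Fix a tempered function $V$. Let $A\ll\Lambda$ be large integers, with $A$ chosen first, and set
\[
D=\tau^A,\qquad h=\tau^{-\Lambda},\qquad\epsilon=\frac1{4k}.
\]
From now on, multiplicative constants may depend on $\Lambda$. \emph{Exponents in bounds of the form $\tau^C$ do not depend on $\Lambda$.} Thus $\tau^Ch^\alpha$ is small for any fixed $\alpha>0$, once $\Lambda$ is large and $J$ is shrunk.

A wavelength $\rho$, equal to a positive integer power of $h$, is specified below. Let $D_j$ and $\omega_j$ be the values of $D$ and $1/(D\rho)$ at $\tau=2^j$. Then $\omega_{j+1}/\omega_j$ is an integer greater than $1$. Let $\theta_j(t)\ge0$ be a standard dyadic partition of unity, with $\theta_j$ supported in $2^{j-1}<\tau<2^{j+1}$.

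An \emph{oscillating function} is a real sum $g=\sum_\nu g_\nu(t,r)\eee^{i\nu t}$, where only frequencies $\nu\in\omega_j\bZ$ occur for $2^j\le\tau\le2^{j+1}$. The coefficients are part of the datum. Equivalently, $g$ is a function of $t$, $r$ and an independent angle, evaluated at the angle $\omega_jt$. We write $\ol g=g_0$ for the mean and $\wt g=g-g_0$.

For a weight $W(t,r)>0$, we write $g\prec W$, or in this section $g=O(W)$, if for all $n,n'\ge0$
\[
|\partial_t^ng_\nu|\lesssim_{n,n'}\tau^{C_{n,n'}}(1+|\nu|/\omega_j)^{-n'}W .
\]
Such bounds multiply, and can be composed with smooth functions having bounded derivatives. We have $\log h\prec1$ and $\ol{\partial_tg}=\partial_t\ol g$. If $g\prec W$, then $\partial_tg\prec W/\rho$.

All our operations are local in $t$. Their estimates hold without change if the input depends smoothly on an extra parameter $\vartheta\in[0,1]$, with derivatives in $\vartheta$ included in the definition of $\prec$. Apply this to inputs $g+\vartheta g'$ on a dyadic time interval, and use the mean value theorem. We obtain the following \emph{difference principle}. If an operation maps inputs $O(W)$ to outputs $O(W')$, then changing the input by $O(h^\alpha W)$ changes the output by $O(h^\alpha W')$.

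\begin{proposition}\label{prop:app}
If $k\le2$, assume that $t^kV\to-\infty$. For $A$ and then $\Lambda$ large, there are a power $\lambda\le h$ of $h$ and an oscillating function $e$ such that $\psi_a=Q_\lambda+Vr^k+e$ has the following properties for $r\le h^\epsilon$.
\begin{enumerate}[(a)]
\item $\cR(\psi_a)\prec r^{k+1/2}$ and $e\prec h^{1/2}y^k$.
\item $\ol e,\ \partial_x\ol e\prec h^{1/2}\min(y,1)+r^{k+1}$.
\item $\wt e\prec h^{1/2}\min(y,1)$ and $\nabla\wt e\prec r^{-1/2}$.
\item If $r_0=\min_{[T/4,4T]}h^\epsilon$, then $\displaystyle\int_{T/4}^{4T}r_0|\nabla\wt e(t,r_0)|^2\ud t\lesssim\tau(T)^{-1}$.
\end{enumerate}
\end{proposition}

\subsection{Proof for $k=1$}
Take $\lambda=\rho=h$. We use only frequencies $0$ and $|\nu|\simeq\omega_j$, for which $\xi:=|\nu|\lambda\simeq1/D$.

Suppose that $(L+\nu^2r^2)g=S$ with $\nu\ne0$ and $S\prec\min(y^3,1)$, and that $g/y$ tends to a limit $O(1)$ at the axis. Then
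\begin{equation}\label{eq:ode}
g\prec\min(y,y^{-1/2}),\qquad g_x\prec\min(y,y^{1/2}).
\end{equation}
Indeed, Gronwall's lemma loses only a power of $D$ on $|\nu|r\le1$. Beyond this radius, $G=r^{1/2}g$ solves $G_{rr}+\nu^2G=O(r^{-2})G+r^{-3/2}S$, and the ODE energy estimate applies. Time derivatives of $g$ solve equations of the same form.

Let $\varphi_j$ solve $(L+\omega_j^2r^2)\varphi_j=0$ with $\varphi_j\sim\sigma$ at the axis. It satisfies \eqref{eq:ode}, but we need a sharper bound. For $\xi y\le\frac12$,
\[
|(\varphi_j-\sigma)_{xx}|\le\tfrac54|\varphi_j-\sigma|+2\xi^2y^{5/4}.
\]
Since $\frac54<(\frac54)^2$, integrating twice gives $|\varphi_j-\sigma|+|(\varphi_j-\sigma)_x|\lesssim\xi^2y^{5/4}$ there. The energy estimate then yields
\begin{equation}\label{eq:amp}
r\big(\omega_j^2\varphi_j^2+(\partial_r\varphi_j)^2\big)\lesssim\xi^{3/2}\omega_j\qquad\text{for }\xi y\ge\tfrac12 .
\end{equation}

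Put $Z_j=\int_{-\infty}^xr^2\sigma\varphi_j$. Then $\sigma(\partial_x\varphi_j-c\varphi_j)=-\omega_j^2Z_j$. Multiplying by $\sigma\varphi_j=r^{-2}\partial_xZ_j$ and integrating, we get
\[
\mathsf q_j:=2\int\sigma^2c\,\varphi_j^2=\omega_j^2\int\frac{Z_j^2}{r^2}\gtrsim D^{-2}.
\]
The lower bound holds because $\varphi_j\simeq\sigma$ for $y\le1$. Let $\mathsf q=\sum\theta_j^2\mathsf q_j$, and define
\[
a=\Big(\frac{8\lambda|V|}{\mathsf q}\Big)^{1/2}\prec h^{1/2},\qquad g_1=a\sum_j\theta_j\varphi_j\cos(\omega_jt).
\]

Let $g_2$ solve $(L+\nu^2r^2)g_{2,\nu}=-(2\sigma cg_1^2)_\nu$, with $g_2/y\to0$ at the axis. By \eqref{eq:ode}, $\wt g_2\prec h\min(y,y^{-1/2})$. For the mean we have
\[
\ol g_2=\sigma\int_{-\infty}^x\sigma^{-2}\mathsf W,\qquad\mathsf W=-2\int_{-\infty}^x\sigma^2c\,\ol{g_1^2}.
\]
Here $\mathsf W\prec hy^4$ for $y\le1$. For $y\ge1$,
\[
\mathsf W=-\tfrac12a^2\mathsf q+O(hy^{-3})=4\lambda V+O(hy^{-3}).
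\]
Hence $\ol g_2-Vr$ and its $x$-derivative are $O(h\min(y,1))$.

Set $g=g_1+g_2$ and $\psi_a=Q_\lambda+g$. By \eqref{eq:taylor},
\[
\cR(\psi_a)=-r^2\partial_t^2Q_\lambda-r^2\sum_\nu\eee^{i\nu t}(2i\nu\partial_t+\partial_t^2)g_\nu+2\sigma c(2g_1g_2+g_2^2)+\cN(g).
\]
We have $\wt g\prec h^{1/2}\min(y,y^{-1/2})\le r^{1/2}$ and $g_2\prec r$. So each term is $O(r^{3/2})$. This proves (a)--(c).

By \eqref{eq:amp}, at $r=r_0$,
\[
r|\nabla\wt e|^2\lesssim a^2\xi^{3/2}\omega_j+\tau^Ch\lesssim|V|D^{-1/2}+\tau^Ch .
\]
This gives (d) for $A$ large. \qed

\subsection{Proof for $k\ge2$}\label{ssec:k2}
Take
\[
\rho=\begin{cases}h,&k=2,\\h^{2k-4},&k\ge3,\end{cases}\qquad\lambda=h\rho,\qquad\varepsilon=h^{2-k}\rho,\qquad z=\frac r\rho=hy .
\]
Thus $\varepsilon\le h$. The ratio $\varepsilon^2/\rho$ equals $h$ if $k=2$, and $1$ if $k\ge3$. Define two classes of oscillating functions:
\begin{align*}
\cX:&\quad\ol g,\ \ol g_x\prec\min(z^k,1),\qquad\wt g\prec\min(z^k,z^{-1/2}),\qquad\wt g_x\prec\min(z^k,z^{1/2}),\\
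\cY:&\quad\ol S\prec\min(yz^k,z^k,1),\qquad\wt S\prec\min(yz^k,z^k,z^{1/2}).
\end{align*}

Let $L_0$ act on the mode $\nu$ as $\partial_x^2-k^2+\nu^2r^2$. It has a right inverse $\mathsf K$, whose kernel with respect to $\mathrm{d}x$ is
\[
\frac\pi2J_k(|\nu|r_<)Y_k(|\nu|r_>)\quad(\nu\ne0),\qquad-\frac1{2k}\Big(\frac{r_<}{r_>}\Big)^k\quad(\nu=0).
\]
Here $r_<$ and $r_>$ are the smaller and the larger of the two radii. The Bessel functions $J_k(s)$ and $Y_k(s)$ are bounded by $Cs^{k}$ and $Cs^{-k}$ for $s\le1$. They and their derivatives are bounded by $Cs^{-1/2}$ for $s\ge1$. It follows that $\mathsf K$ maps elements of $\cY$ supported in $r\le1$ into $\cX$. The integrals lose only logarithms of $h$.

Finally, choose a polynomial $u=Vr^k+V_1r^{k+2}+\cdots$ with tempered coefficients such that $\cR(u)\prec r^n$, where $n=n(k)$ is large. The coefficients are found recursively, because $\partial_x^2-k^2$ does not annihilate $r^{k+2i}$ for $i\ge1$.

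\medskip\noindent\textbf{Step 1. The ansatz.}
Let $\kappa=\int y^2\sigma^2$. Given $\gamma\in\varepsilon\cX$, define
\[
s=-\frac{2k}{\kappa\lambda^2}\int\sigma^3\gamma,\qquad R=2k^2\sigma^2\gamma+kr^2\sigma s,\qquad g^\flat=-\sigma\int_{-\infty}^x\sigma^{-2}\int_{-\infty}^{x'}\sigma R .
\]
Then $\int\sigma R=0$ and $Lg^\flat=-R$. Since $\gamma\prec\varepsilon h^ky^k$, we get
\[
s\prec\rho^{-1},\qquad R,\ g^\flat,\ g^\flat_x\prec\varepsilon h^ky^2\sigma .
\]
Set
\[
g=\gamma+\chi(z)g^\flat\in\varepsilon\cX,\qquad m=\ol s,\qquad p=-\sum_{\nu\ne0}\nu^{-2}s_\nu\eee^{i\nu t}\prec\rho,\qquad q=Q_{\lambda\eee^p}.
\]
The ansatz is $\psi_a=q+u+g$. We allow for the moment an extra term in the equation, and write
\[
\cF[\gamma]:=\cR(q+u+g)+kmr^2\sigma=:L_0\gamma+\cM[\gamma].
\]
We claim that
\begin{equation}\label{eq:M}
\chi(r/h^\epsilon)\,\cM[\gamma]\in h^\epsilon\varepsilon\cY .
\end{equation}

We have $p_t\prec1$ and $p_{tt}=\wt s+O(1)$, and so $\cR(q)=kr^2\sigma\wt s+O(r^2\sigma)$. Therefore
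\begin{align*}
\cM[\gamma]={}&(1-\chi(z))R+[\partial_x^2,\chi(z)]g^\flat+\chi(z)r^2\sum_\nu\nu^2g^\flat_\nu\eee^{i\nu t}\\
&-r^2\sum_\nu\eee^{i\nu t}(2i\nu\partial_t+\partial_t^2)g_\nu+\cR(u)\\
&+O(r^2\sigma)-\big(f(q+u)-f(q)-f(u)\big)\\
&-\big(f(q+u+g)-f(q+u)-f'(Q_\lambda)g\big).
\end{align*}
We check the four lines for $r\le2h^\epsilon$.
\begin{itemize}
\item The first two terms of line one live on $z\ge1$, and are $O(\varepsilon h^{2k-2})$. The third is $O(\varepsilon h^{k+2}y^4\sigma)$ and lives on $z\le2$. Since $k\ge2$, this line lies in $h^2\varepsilon\cY$.
\item In line two, the sum has oscillating part $O(rz\,\varepsilon\min(z^k,z^{-1/2}))$ and mean $O(r^2\varepsilon\min(z^k,1))$. So it lies in $h^\epsilon\varepsilon\cY$, as does $\cR(u)$.
\item Line three is $O(r^2\sigma+r^k\sigma)=O(\lambda^2\min(y^{k+2},1))$. As $\lambda^2=\rho\varepsilon h^k$, it lies in $\rho\varepsilon\cY$.
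\item Line four is $g$ times a factor $O(\rho\sigma+r^k+\varepsilon\min(z^k,1))=O(h^\epsilon\min(y,1))$.
\end{itemize}
This proves \eqref{eq:M}.

\medskip\noindent\textbf{Step 2. Iteration.}
For a non-oscillating amplitude $a(t)\prec1$, define
\[
w=\varepsilon a\sum_\nu a_\nu J_k(|\nu|r)\eee^{i\nu t},\qquad a_\nu(t)=\sum_j\theta_j(t)\,\mathbf 1_{\{|\nu|/\omega_j\in\{1,\dots,D_j\}\}} .
\]
Then $w\in\varepsilon\cX$ and $L_0w=0$. Put
\[
\gamma_0=w,\qquad\gamma_{i+1}=w-\mathsf K\big(\chi(r/h^\epsilon)\cM[\gamma_i]\big).
\]
By \eqref{eq:M} and the difference principle, $\gamma_{i+1}-\gamma_i\in h^{(i+1)\epsilon}\varepsilon\cX$. For $r\le h^\epsilon$ we have $\cF[\gamma_{i+1}]=\cM[\gamma_{i+1}]-\cM[\gamma_i]$. After a number of steps depending only on $k$, we reach $\gamma$ with
\begin{equation}\label{eq:iter}
\gamma-w\in h^\epsilon\varepsilon\cX,\qquad\cF[\gamma]\prec hr^{k+1}\quad\text{for }r\le h^\epsilon .
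\end{equation}
Denote the resulting coefficient $m$ by $m[a]$. It remains to choose $a$ so that $m[a]$ is negligible.

\medskip\noindent\textbf{Step 3. Computation of $m[a]$.}
Put $\ell=\log\lambda+p$, $G=u+g$ and $\phi=\eee^{-k\ell}\sin q$. Let $L_q$ and $\cN_q$ be the operators of \eqref{eq:taylor} at the scale $\eee^\ell$. Then
\[
\cF=L_qG-r^2G_{tt}+kr^2\sin q\,(\ell_{tt}-k\ell_t^2\cos q)+kmr^2\sigma+k^2G^2\sin2q+\cN_q(G).
\]
Multiply by $\lambda^{k-2}\phi\chi_*$, where $\chi_*=\chi(2r/h^\epsilon)$, integrate in $x$, and take the mean. By \eqref{eq:iter}, the left side gives $O(h^\epsilon)$. We treat the six terms on the right in order.

(1) Since $L_q\phi=0$, only the region $r\simeq h^\epsilon$ contributes. There $G=Vr^k+O(r^{k+2}+\varepsilon)$ and $\phi=2r^{-k}(1+O(h))$. Hence
\[
\lambda^{k-2}\int G\big(\phi\,\partial_x^2\chi_*+2\phi_x\partial_x\chi_*\big)=4k\lambda^{k-2}V+O(h^\epsilon).
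\]

(2) We use the identity
\[
\ol{G_{tt}\phi}=\partial_t^2\ol{G\phi}-\partial_t\ol{G\phi_t}-\ol{G_t\phi_t},
\]
together with $\phi_t\prec\lambda^{-k}(1+c)\sigma$ and $G_t\prec h^2y^k$. The first two terms contribute
\[
O\Big(\int\chi_*y^2\sigma\big(\varepsilon\min(z^k,1)+r^k\big)\Big)=O(\rho+h^{2\epsilon}).
\]
The last contributes $O(h^2\int y^{k+2}(1+c)\sigma)=O(h^2)$.

(3) Removing the cutoff costs $O(\rho^{-1}\lambda^2h^{-2\epsilon})$. Since $k\int y^2\sigma^2c=-\kappa$, the integral is then $k\kappa\,\eee^{(2-k)p}(\ell_{tt}+\ell_t^2)$. We have $\ol{\eee^{(2-k)p}p_t}\prec\rho$. Differentiating this in $t$ gives $\ol{\eee^{(2-k)p}p_{tt}}=(k-2)\ol{p_t^2}+O(\rho)$. So the contribution is
\[
k\kappa\Big(\frac{\lambda''}\lambda+(k-1)\ol{p_t^2}\Big)+O(h^\epsilon).
\]
Insert \eqref{eq:iter} and the leading term of $J_k$ at $0$ into the definition of $s$. This gives $(k-1)\ol{p_t^2}=\mathsf qa^2+O(h^\epsilon)$, where
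\[
\mathsf q=C_k\sum_\nu a_\nu^2(\rho|\nu|)^{2k-2}\simeq D,\qquad C_k>0 .
\]

(4) This term gives $k\kappa m(1+O(h^\epsilon))$.

(5) Since $G\prec\varepsilon h^ky^k=\lambda hy^k$, this term gives $O(h^2)$.

(6) Write $\cN_q(G)=\frac23k^2G^3+O(G^5+\sigma G^2)$. The term $\sigma G^2$ is handled as in (5). We have $G-w\prec r^k+h^\epsilon\varepsilon\min(z^k,1)$ and $\lambda^{k-2}\varepsilon^3\rho^{-k}=\varepsilon^2/\rho\le1$. So, up to $O(h^\epsilon)$, we may drop $G^5$, replace $G$ by $w$, and replace $\phi\chi_*$ by $2r^{-k}$. What remains is $\frac43k^2\lambda^{k-2}\int r^{-k}\ol{w^3}$. For $\nu,\nu'>0$,
\begin{equation}\label{eq:bessel}
\int_0^\infty J_k(\nu r)J_k(\nu'r)J_k((\nu+\nu')r)\frac{\mathrm{d}r}{r^{k+1}}=\frac{(k-1)!}{2^{k+1}(k!)^2}\Big(\frac{\nu\nu'}{\nu+\nu'}\Big)^k .
\end{equation}
This is the endpoint case of \cite[6.578]{GR}. It also follows from Plancherel's theorem in $\bR^{2k}$. Indeed, the radial function $r^{-2k}J_k(\nu r)J_k(\nu'r)$ has spectrum in the ball of radius $\nu+\nu'$, and $r^{-k}J_k((\nu+\nu')r)$ is a multiple of the Fourier transform of that ball. By \eqref{eq:bessel}, the contribution is $k\kappa(\varepsilon^2/\rho)\,\mathsf ca^3+O(h^\epsilon)$, where
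\[
\mathsf c=C_k'\sum_{\nu,\nu'>0}a_\nu a_{\nu'}a_{\nu+\nu'}\Big(\frac{\rho\nu\nu'}{\nu+\nu'}\Big)^k\simeq D^2,\qquad C_k'>0 .
\]
The lower bounds for $\mathsf q$ and $\mathsf c$ hold because $a_\nu\ge0$, and at each time some $\theta_j$ is at least $\frac12$.

Adding the six terms, we get $m=-\mathsf P(a)+O(h^\epsilon)+m\,O(h^\epsilon)$, where
\[
\mathsf P(a)=\frac{\lambda''}\lambda+\mathsf qa^2+\begin{cases}4V/\kappa,&k=2,\\\mathsf ca^3,&k\ge3.\end{cases}
\]
Starting from $m\prec\rho^{-1}$ and using this relation finitely many times, we obtain
\begin{equation}\label{eq:m}
m[a]=-\mathsf P(a)+O(h^\epsilon).
\end{equation}

\medskip\noindent\textbf{Step 4. Choice of the amplitude.}
We have $\lambda''/\lambda\simeq t^{-2}$, and this quantity is positive.

If $k=2$, then $t^2V\to-\infty$. After shrinking $J$, the polynomial $\mathsf P$ has a root $a_*\simeq(|V|/D)^{1/2}$.

If $k\ge3$, then $\mathsf P$ has a unique negative root $a_*$. It satisfies
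\[
\mathsf q/\mathsf c\le|a_*|\lesssim D^{-1}+(tD)^{-2/3},\qquad\mathsf P'(a_*)\ge\mathsf ca_*^2 .
\]

In both cases $a_*\prec1$ and $1/\mathsf P'(a_*)\prec1$. Define
\[
a^{(0)}=a_*,\qquad a^{(i+1)}=a^{(i)}+\frac{m[a^{(i)}]}{\mathsf P'(a_*)} .
\]
Apply the difference principle to the remainder in \eqref{eq:m}. By induction, $m[a^{(i)}]\prec h^{(i+1)\epsilon}$. After finitely many steps we have $a=a_*+O(h^\epsilon)$ with $mr^2\sigma\prec r^{k+1}$. By \eqref{eq:iter}, $\cR(\psi_a)\prec r^{k+1}$.

Now $e=(q-Q_\lambda)+(u-Vr^k)+g$. The function $q-Q_\lambda$ and its $x$-derivative are $O(\rho\sigma)$, and its $t$-derivative is $O(\sigma)$. Also $g\in\varepsilon\cX$ and $\varepsilon^2\le\rho$. Properties (a)--(c) follow.

At $r=r_0$ we have $r^{1/2}\nabla(\wt e-w)\prec h^\epsilon$. In $\int r_0|\nabla w|^2\ud t$, the products of distinct modes contribute at most $\tau^C\rho$, by integration by parts in $t$. The integral in (d) is therefore bounded by a constant times
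\[
T\sup_{[T/4,4T]}\Big(\frac{\varepsilon^2}\rho a_*^2D\Big)+\tau^Ch^{\epsilon}.
\]
If $k=2$, this is at most $\tau^Ch^\epsilon$. If $k\ge3$, then $a_*^2D\lesssim D^{-1}+t^{-4/3}D^{-1/3}$, and we take $A$ large. This proves (d). \qed

\section{Proofs of the remaining theorems}

\begin{lemma}[Insertion of a bubble]\label{lem:insert}
Let $V$ have type $(\iota_1,\dots,\iota_N)$. If $k\le2$, assume that $t^kV\to-\infty$. Then there is a function $V_+$ of type $(1,\iota_1,\dots,\iota_N)$ with $t^kV_+\to\infty$.
\end{lemma}

\begin{proof}
Let $\psi_a$ be given by Proposition \ref{prop:app}. By (a), locally in $t$ and together with all time derivatives, $\psi_a=O(r^k)$ and $(\partial_x^2-k^2)\psi_a=O(r^{k+1/2})$. Hence
\[
\psi_a=V_+(t)r^k+O(r^{k+1/2}),
\]
and this expansion may be differentiated once. Again by (a), $V_+$ is tempered and $\lambda^kV_+\to2$. For large $\Lambda$ we have $\lambda\ll\lambda_1$ and $\lambda\ll t$. It remains to compare $\psi_{V_+}$ with $Q_\lambda+\psi_V$.

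Fix $T$, and work in the triangle $t\pm r\in[T/4,4T]$, with $\tau=\tau(T)$ and $r_0$ as in (d). For $r\le r_0$, apply Lemma \ref{lem:side}(a) to $\psi_a$ and to $Vr^k$. This gives
\[
\psi_{V_+}-Q_\lambda-\psi_V=e+e_1,\qquad|e_1|+r|\nabla e_1|\lesssim\tau^Cr^{k+1/2}.
\]
By (b) and (c), the squared $\cE(r\le r_0)$ norm of $\bs\psi_{V_+}-\bs Q_\lambda-\bs\psi_V$ is at most $\tau^Ch^\epsilon$, up to a constant.

For $r\ge r_0$, put $U=r^{1/2}(\psi_{V_+}-\pi-\psi_V)$. Note that $h^{1/2}+(\lambda/r_0)^k\lesssim r_0^{k+1/2}$. On $r=r_0$ we can therefore write
\[
U=r^{1/2}\wt e+U_1,\qquad|r^{1/2}\wt e|+|U_1|+r_0|\nabla U_1|\lesssim\tau^Cr_0^{k+1}.
\]
On this line, $\partial_r(r^{1/2}\wt e)$ has mean zero and is $\prec1$. Its integral over any subinterval is thus $\lesssim\tau^Ch$, by integration by parts. D'Alembert's formula shows that the free wave $U_0$ with the data of $U$ satisfies
\[
|U_0|\lesssim\tau^Cr_0^kr\le\tau^Cr_0^{1/4}r^{k+3/4}.
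\]
Lemma \ref{lem:side}(b) gives $|U|/r+|\nabla(U-U_0)|\lesssim\tau^Ch^{\epsilon/4}$ in the whole triangle above $r_0$.

The functions $(\partial_r\pm\partial_t)U_0$ are constant along characteristics. Consider the segments
\[
\{t=T,\ r_0\le r\le T/2\},\qquad\{T\le t\le2T,\ r=t/2\}.
\]
By (d), for $\Lambda$ large, the integral of $|\nabla U|^2+U^2/r^2$ over each of them is $\lesssim\tau^{-1}$. Also $\|\bs Q_\lambda-\bs\pi\|_{\cE(r\ge r_0)}\to0$. The first segment thus gives \eqref{eq:type1} for $V_+$. Summing over dyadic $T$, the second gives \eqref{eq:type2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Lemma \ref{lem:ext}, it suffices to find $V$ of type $\vec\iota$.

If $k\ge3$, start with $V=0$, which has the empty type. Apply Lemma \ref{lem:insert} and the symmetry $V\mapsto-V$ repeatedly. This produces every pattern.

If $k\le2$, the same induction produces every alternating pattern, provided we start from some $V$ of type $(1)$ with $t^kV\to\infty$. In the global case take $V=2$, so that $\psi_V=Q$.

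In the blow-up case put $s=|\log t|$ and $V=2(s/t)^k$. On $r\le t/2$, let
\[
\psi_a=Q(2s\,\eee^\Theta),\qquad\Theta=\log\frac r{t+\sqrt{t^2-r^2}} .
\]
One checks that $\Theta_{xx}=r^2\Theta_{tt}$ and $\Theta_x^2-r^2\Theta_t^2=1$. So $\psi_a$ would be an exact solution if $s$ were constant. With $\lambda=t/s$, the terms containing a derivative of $s$ give
\[
|\cR(\psi_a)|\lesssim\frac{r^2\sigma}{t^2s}=s^{-3}y^2\sigma\lesssim s^{-3}y^{k+1/4}\le s^{-3/4}(r/t)^{k+1/4}.
\]
Moreover $\psi_a=Vr^k+O(r^{k+2})$ at the axis. Lemma \ref{lem:side}(a) yields
\[
|\psi_V-\psi_a|+r|\nabla(\psi_V-\psi_a)|\lesssim s^{-3/4}(r/t)^{k+1/4}.
\]
Since $\|\bs\psi_a-\bs Q_\lambda\|_{\cE(r\le t/2)}\to0$, we get \eqref{eq:type1}. On $r=t/2$ we have $|\psi_V-\pi|+t|\nabla\psi_V|\lesssim s^{-3/4}$, which gives \eqref{eq:type2}.

Reversing time in the blow-up case completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor}]
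Theorem \ref{thm:rigid} shows that each of (i) and (ii) implies (iii). Theorem \ref{thm:exist} gives the converse implications.

For a forward global solution in $\cE_{\ell,m}$, Theorem \ref{thm:res} gives $m-\ell=\sum\iota_j$. If $k\le2$, this sum lies in $\{-1,0,1\}$ by Theorem \ref{thm:rigid}. The same holds backward in time, which proves the first claim of the corollary.

If $|m-\ell|\le1$, the class contains a static solution. If $k\ge3$ and $|m-\ell|\ge2$, apply Theorem \ref{thm:exist} with $|m-\ell|$ equal signs, and add $\ell\pi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Cote} R. C\^ote, \emph{On the soliton resolution for equivariant wave maps to the sphere}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel and F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).

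\bibitem{GR} I. S. Gradshteyn and I. M. Ryzhik, \emph{Table of Integrals, Series, and Products}, 7th ed., Academic Press, 2007.

\bibitem{HK} S. Hwang and K. Kim, \emph{Construction of infinite time bubble tower solutions to critical wave maps equation}, arXiv:2603.01793.

\bibitem{J} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019).

\bibitem{JK} J. Jendrej and J. Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, arXiv:2501.08396.

\bibitem{JL-thr} J. Jendrej and A. Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}, Invent. Math. 213 (2018).

\bibitem{JL-two} J. Jendrej and A. Lawrie, \emph{Continuous time soliton resolution for two-bubble equivariant wave maps}, Math. Res. Lett. 29 (2022).

\bibitem{JL-res} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025); arXiv:2106.10738.

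\bibitem{JYZ} J. Jendrej, Y. Yin and L. Zhao, \emph{Nonexistence of blow-up solutions with smooth radiation for energy-critical equivariant wave maps}, arXiv:2607.04952.

\bibitem{JiaK} H. Jia and C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. 139 (2017).

\bibitem{KP} J. Krieger and J. M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.

\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).

\bibitem{LL} L. D. Landau and E. M. Lifshitz, \emph{Mechanics}, 3rd ed., Pergamon Press, 1976.

\bibitem{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. Inst. Hautes \'Etudes Sci. 115 (2012).

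\bibitem{RS} I. Rodnianski and J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010).

\bibitem{R} C. Rodriguez, \emph{Threshold dynamics for corotational wave maps}, Anal. PDE 14 (2021).

\bibitem{STZ} J. Shatah and A. S. Tahvildar-Zadeh, \emph{On the Cauchy problem for equivariant wave maps}, Comm. Pure Appl. Math. 47 (1994).

\end{thebibliography}

\end{document}
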